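\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\rd}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Rf}{\mathcal{R}}
\newcommand{\MA}{M_{\mathcal{A}}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Price's law for a self-gravitating massive scalar field}
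\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the late-time behavior of small, compactly supported, spherically symmetric perturbations of a Schwarzschild or sub-extremal Reissner--Nordstr\"om black hole by a self-gravitating massive real scalar field. The exterior settles down to a nearby black hole of the same family, the scalar field has an oscillating $v^{-5/6}$ tail, and the mass of the black hole converges at the rate $v^{-2/3}$. This proves, for small data, the massive uncharged case of the generalized Price law conjectured by Van de Moortel. No energy or local decay estimate is assumed. The gravity of the scalar field acts as a time-dependent potential of size $r^{-1}$, a full power beyond the scale-critical potentials reached by the $r^p$ method. We control it using a gauge tied to the scale $r\sim v^{2/3}$ and one-sided propagation estimates on ingoing null cones.
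\end{abstract}

\section{Introduction}
The $r^p$ method of Dafermos--Rodnianski \cite{DR10} turns energy boundedness and integrated local decay into decay in time for massless waves. Van de Moortel \cite{VdM25} extended it to small time-dependent potentials of the scale-critical size $r^{-2}$. Such potentials arise in nonlinear coupled problems \cite{VdM22}, and it is there that decay rates matter most: the behavior of matter on the event horizon of a dynamical black hole governs the singularity in its interior. For scalar fields in spherical symmetry, the expected rates form the generalized Price law conjecture of \cite[Section 1.2.2]{VdM18}.

In this paper we treat the massive, uncharged case of that conjecture. The equations are
\begin{equation}\label{EMKG}
\begin{gathered}
Ric(g)-\tfrac12R(g)g=2\,d\phi\otimes d\phi-(g^{\mu\nu}\rd_\mu\phi\,\rd_\nu\phi+m^2\phi^2)g+2T^{EM}[\mathcal F],\\
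\Box_g\phi=m^2\phi,\qquad d\mathcal F=d\star\mathcal F=0,
\end{gathered}
\end{equation}
where $\phi$ is real and $T^{EM}$ is the Maxwell stress tensor. We scale the mass $m>0$ to $m=1$. In spherical symmetry the Maxwell field is described by a constant charge $\ee$, and $\ee=0$ gives the Einstein--Klein--Gordon system. We write the metric in ingoing coordinates,
\begin{equation}\label{bondi}
g=-e^{2\beta}\DD\,dv^2+2e^{\beta}dv\,dr+r^2d\sigma_{\mathbb S^2},\qquad \DD=1-\frac{2\varpi}{r}+\frac{\ee^2}{r^2},
\end{equation}
where $\varpi(v,r)$ is the renormalized Hawking mass. The Reissner--Nordstr\"om solution has $\phi=\beta=0$ and $\varpi=M$. We then denote $\DD$ by $D_M(r)$, and set $r_\pm(M)=M\pm\sqrt{M^2-\ee^2}$.

Two profiles describe the tail. The first is the solution $u_M(r)$ of
\[
(D_Mu')'-2iu'-(1+D_M'/r)u=0
\]
which is smooth at $r_+(M)$ and equals $1$ there. The second is
\begin{equation}\label{T.def}
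\TT_M(v)=v^{-5/6}e^{-iv}\sum_{n\geq1}n^{1/3}\gamma_M^{\,n-1}\exp\Big(\frac{3i}{2}(2\pi nM)^{2/3}v^{1/3}\Big).
\end{equation}
The constant $\gamma_M$, defined in Lemma~\ref{green}, satisfies $|\gamma_M|<1$.

\begin{thm}\label{main}
Let $0\leq|\ee|<M_0$, $r_-(M_0)<r_0<r_+(M_0)$, $R_0\geq2r_+(M_0)+1$ and $\delta_0>0$. There exist $N\in\mathbb N$, $c_0>0$, $\ep_0>0$ and $r_1\in(r_0,r_+(M_0))$ with the following property.

Let $\phi_0\in C^\infty([r_0,\infty))$ vanish for $r\geq R_0$, with $\ep:=\|\phi_0\|_{H^N}\leq\ep_0$. Consider the spherically symmetric solution of \eqref{EMKG} with $\phi=\phi_0$ on the ingoing cone $\{v=1\}$, which is Reissner--Nordstr\"om with parameters $(M_0,\ee)$ outside the outgoing cone of the sphere $(v,r)=(1,R_0)$.

Then the solution exists on $\{v\geq1,\ r\geq r_1\}$. It has an event horizon $\HH=\{r=r_{\HH}(v)\}$, and $r_\HH(v)\to r_+(M_\infty)$ for some $M_\infty=M_0+O(\ep^2)$. Normalize $v$ by $\beta|_\HH=0$. Then
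\begin{equation}\label{main.energy}
|\varpi(v,r)-M_\infty|\ls\ep^2v^{\delta_0}\Big(v^{-2/3}+\frac{r^2}{v^2}\Big).
\end{equation}
There exists $A\in\mathbb C$ such that, for every $R$ and all $r_1\leq r\leq R$,
\begin{equation}\label{main.tail}
\sum_{|\alpha|\leq1}\Big|\rd_{v,r}^\alpha\Big(r\phi-\Re\big[A\,u_{M_\infty}(r)\TT_{M_\infty}(v)\big]\Big)\Big|\ls_R\ep\,v^{-5/6-c_0}.
\end{equation}
Along the event horizon,
\begin{equation}\label{main.mass}
M_\infty-\varpi|_\HH(v)=\frac34|A|^2\Big(\sum_{n\geq1}n^{2/3}|\gamma_{M_\infty}|^{2n-2}\Big)v^{-2/3}+O(\ep^2v^{-2/3-c_0}).
\end{equation}
Finally, uniformly in the data as $\ep\to0$,
\begin{equation}\label{main.A}
A=e^{i}\LL_{M_0}(r\phi_0)+o(\ep),
\end{equation}
where $\LL_{M_0}$ is the real-linear map \eqref{L.def}, which maps the space of data onto $\mathbb C$.
\end{thm}

Small compactly supported perturbations on a spacelike slice crossing the horizon induce data of this form on a later ingoing cone, by Cauchy stability and Birkhoff's theorem. The theorem therefore also covers the Cauchy problem.

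\subsection{The principle behind the tail}
At large distances, a wave of frequency $1-E$ with $0<E\ll1$ moves like a Kepler particle with binding energy $E$. It travels out to $r\sim E^{-1}$ and returns after a time $\sim E^{-3/2}$. The black hole then absorbs a fixed fraction of it. Localized data put a mass $\sim E$ into binding energies below $E$. Hence the bound mass left at time $v$ is $\sim v^{-2/3}$, and it sits at $r\sim v^{2/3}$. Its flux into the black hole is $\sim v^{-5/3}$, so $|\phi|\sim v^{-5/6}$. The same count gives the fallback rate of tidal debris \cite{Ree88}. The $n$-th term of \eqref{T.def} consists of the waves which are returning for the $n$-th time.

\subsection{The strategy to address the gravity of the field}
The unbound part of the field carries a mass $\sim\ep^2$ at $r\sim v$, where it creates a potential of size $\ep^2/v$. On the other hand, an $L^2$-normalized source at radius $R$ can contribute $R^{3/4}$ to the amplitude of the tail. A direct use of Duhamel's formula thus leads to the divergent integral $\int v^{3/4}v^{-1}dv$. We must show that almost none of this source ever comes back. There are three ingredients.

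\begin{enumerate}[I.]
\item We replace $r$ by a slightly modified affine parameter $s$ on the ingoing cones, and normalize both $v$ and $s$ at the moving scale $r\sim v^{2/3}$. The mass of the field then controls \emph{two} derivatives of the main part of the metric perturbation. No dispersive estimate is needed at $r\sim v$. Moreover, $\rd_s$ has the red-shift sign at all radii, which gives the higher-order estimates.

\item On an ingoing cone, a free wave $e^{i\xi s}$ has velocity $ds/dv=\frac12(1-\xi^{-2})$. Being outgoing is therefore just the condition $|\xi|>1$ on the Fourier support. We prove two monotonicity formulas on the dynamical metric (Proposition~\ref{propagation}): slow waves cannot be far away, and fast waves which are far away stay there. They take the place of the $r^p$ hierarchy.

\item The first formula splits the nonlinearity at radius $R\gg v^{2/3}$ into an outgoing part and a remainder of size about $(vR)^{-1}$. The outgoing part is non-resonant with the Green's function (Proposition~\ref{outgoing}). All the other terms contribute about $\int v^{-10/9}dv$ to the amplitude, and this converges.
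\end{enumerate}

\subsection{Consequences for the black hole interior}
Suppose that the event horizon of a spherically symmetric solution of \eqref{EMKG} settles down to Reissner--Nordstr\"om parameters with $0<|\ee|<M_\infty$, and that $|\phi|+|\rd_v\phi|\ls v^{-p}$ along it for some $p>\frac12$. Van de Moortel \cite{VdM18} proved that the interior then has a non-empty Cauchy horizon near timelike infinity. If in addition $\int_v^\infty|\rd_v\phi|^2\gtrsim v^{1-2p}$, then $Ric(X,X)$ blows up there, for a null geodesic field $X$ transverse to the Cauchy horizon. Theorem~\ref{main} supplies these hypotheses with $p=\frac56$.

\begin{cor}\label{interior}
If $\ee\neq0$, the maximal development of the data of Theorem~\ref{main} has a non-empty Cauchy horizon emanating from timelike infinity. If also $A\neq0$, the curvature blows up on this Cauchy horizon near timelike infinity.
\end{cor}

\subsection{Previous works and sharpness of the decay}
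For a self-gravitating massless real field, Price's law is due to Dafermos--Rodnianski \cite{DR05}, with generic lower bounds by Luk--Oh \cite{LO19}. For massless charged fields on a fixed black hole, see \cite{VdM22,Gaj26}. The stability of Minkowski space with a massive field is proved in \cite{LM16,IP22}.

The $t^{-5/6}$ tail of a linear massive scalar field was predicted by Koyama--Tomimatsu \cite{KT01} and observed numerically in \cite{BK04}; see \cite{FKSY02} for Dirac fields. Pasqualotto, Shlapentokh-Rothman and Van de Moortel \cite{PSV23} proved it for each angular mode on a fixed Reissner--Nordstr\"om background. They found the series \eqref{T.def}, which corrects the single sinusoid of earlier predictions, and they pointed to the nonlinear problem as the next step. The sum over angular modes is treated in \cite{SV24}, and nonlinear massive tails are discussed in the physics paper \cite{Sha26}. To our knowledge, no rate of decay had been proved for \eqref{EMKG} outside an asymptotically flat black hole.

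Our turning point and stationary phase analysis follows the mechanism of \cite{PSV23}. We include a proof because we need uniformity in the size of the support of the data. Affine-null coordinates are familiar in numerical relativity \cite{COW19}. The red-shift estimates follow \cite{DR09}, and Proposition~\ref{propagation} is inspired by the propagation estimates of Sigal--Soffer \cite{SS87} and Graf \cite{Gra90}.

By \eqref{main.A}, for every $a>0$ we have $A\neq0$ for all sufficiently small data with $|\LL_{M_0}(r\phi_0)|>a\|\phi_0\|_{H^N}$. The rates in \eqref{main.tail} and \eqref{main.mass} are thus attained outside an arbitrarily thin cone around a subspace of codimension two. We do not prove that $A\neq0$ on a dense set, so Corollary~\ref{interior} falls short of strong cosmic censorship. Large data and charged scalar fields are not treated.

\section{Preliminary}
\subsection{The equations and the choice of coordinates}
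In the coordinates \eqref{bondi}, set
\[
\psi=r\phi,\qquad Y=2\rd_v+e^\beta\DD\rd_r,\qquad \Xi=\frac{2\varpi}{r^2}-\frac{2\ee^2}{r^3},\qquad\lambda=1-\phi^2.
\]
The vector field $Y$ is outgoing null, and \eqref{EMKG} becomes
\begin{equation}\label{system}
\begin{aligned}
\rd_r\beta&=r(\rd_r\phi)^2,& 2\rd_r\varpi&=r^2\big(\DD(\rd_r\phi)^2+\phi^2\big),\\
\rd_rY\psi&=e^\beta(\lambda+\Xi/r)\psi,\qquad& 2Y\varpi&=r^2\big(e^{-\beta}(Y\phi)^2+\phi^2Yr\big).
\end{aligned}
\end{equation}
These equations imply $[\rd_r,Y]=e^\beta(\Xi-r\phi^2)\rd_r$ and $r\rd_rY\phi+Y\phi+(Yr)\rd_r\phi=e^\beta r\phi$. Applying $Y$ to the first equation then gives
\begin{equation}\label{curv0}
\rd_r\big(Y\beta+e^\beta(\Xi-r\phi^2)\big)=e^\beta\Big(-\frac{4\varpi}{r^3}+\frac{6\ee^2}{r^4}\Big)-2\rd_r\phi\,Y\phi.
\end{equation}

Fix $0\leq\chi\in C_c^\infty((1,2))$ with $\int\chi=1$, and let $\ell(v)=R_0v^{2/3}$. We normalize $v$, and define $s(v,r)$, by
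\begin{equation}\label{gauge}
\rd_rs=\lambda e^\beta,\qquad\int\chi(r/\ell)(s-r)\,dr=0,\qquad\int\chi'(r/\ell)(s-r)\,dr=0.
\end{equation}
To achieve this, start from any advanced time $\bar v$, with coefficient $\bar\beta$. Since $e^\beta dv=e^{\bar\beta}d\bar v$, the last condition is the ODE $dv/d\bar v=\ell(v)^{-1}\int\chi(r/\ell(v))\lambda e^{\bar\beta}dr$. We solve it with $v=1$ on the initial cone. The middle condition then fixes the constant of integration in $s$. On the initial cone, $s=r$ for $r\geq R_0$. \emph{We use this normalization of $v$ until Section~\ref{finish}.}

From now on, derivatives are taken in the coordinates $(v,s)$ unless indicated otherwise. We have $Y=2\rd_v+F\rd_s$ with $F=Ys$, and the Klein--Gordon equation reads
\begin{equation}\label{KG}
\zeta:=2\psi_v+F\psi_s,\qquad\zeta_s=W\psi,\qquad W=1+\frac{\Xi}{\lambda r}.
\end{equation}
The commutator formula gives $F_s=Y\log\lambda+Y\beta+e^\beta(\Xi-r\phi^2)$. We differentiate, use \eqref{curv0}, and write $\phi_sY\phi=(\phi Y\phi)_s-\phi\,\rd_sY\phi$. The result is
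\begin{equation}\label{curv}
\rd_s\big[F_s+2(1+\lambda^{-1})\phi Y\phi\big]=\frac1\lambda\Big(-\frac{4\varpi}{r^3}+\frac{6\ee^2}{r^4}+2\phi^2\Big)-\frac{2\phi}{r}\big(r_sY\phi+\phi_sYr\big).
\end{equation}

We fix radii $r_0<s_0<r_1<r_+(M_0)<s_1<s_2<R_0$ with $s_2-s_0$ small, and work on $\{s\geq s_0\}$. We will have $F<0$ at $s=s_0$, so this boundary is spacelike and needs no boundary condition. We use the standard local theory of the spherically symmetric characteristic problem (see \cite{Kom13}): a smooth solution continues as long as $r$ stays away from zero and the metric and the field stay bounded and non-degenerate in $C^1$.

\subsection{Conventions}
Throughout, $M$ is a parameter close to $M_0$, and we write
\[
D=D_M(s),\qquad W_M=1+D'/s,\qquad P\psi=2\psi_{vs}+(D\psi_s)_s-W_M\psi.
\]
Note that $D'$ is positive and comparable to $s^{-2}$ on $[s_0,\infty)$. Norms are taken over $s\geq s_0$ unless a range is given, and $\|\cdot\|$ is the $L^2$ norm. Radii called $R$ or $R'$ are at least $R_0$. We choose parameters in the order
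\[
1\gg\eta\gg\delta\gg\nu\gg1/N,\qquad\text{with }\delta\ll\delta_0.
\]
Constants in $\ls$ may depend on these parameters and on $M_0,\ee,r_0,R_0$, and are uniform in $M$. The notation $X\la X'$ means $X\ls v^{C\delta}X'$. Any constant $C$ in an \emph{exponent} is absolute. We write $O(X^{-\infty})$ for a quantity which is $O_n(X^{-n})$ for all $n$.

\subsection{Energy estimates}
The first lemma reduces all boundedness statements to a bound on $\iint s^{-2}\psi^2$.

\begin{lemma}\label{energy}
Let $\psi$ be smooth and compactly supported in $s$, with $\rd_sY\psi=W\psi$, where $Y=2\rd_v+F\rd_s$. Put $\zeta=Y\psi$ and $\iota=v^{-7/4}1_{s\leq R_0v}$. Suppose that $F(v,s_0)<0$ and that, from $s_0$ to the outer edge of the support,
\begin{gather*}
W\geq\tfrac12,\qquad|F|\ls1,\qquad cs^{-2}-\iota\leq F_s\leq Cs^{-2}+\iota,\\
|YW|+\sum_{2\leq i\leq N}|\rd_s^iF|+\sum_{i\leq N-1}|\rd_s^i(W-1)|\ls s^{-2}.
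\end{gather*}
Then for $1\leq v_1\leq v_2$ and $0\leq j\leq N$, with $\mathcal I=\int_{v_1}^{v_2}\|s^{-1}\psi\|^2dv$,
\[
\|\psi(v_2)\|_{H^j}^2\ls\|\psi(v_1)\|_{H^j}^2+\mathcal I,\qquad\|\zeta(v_2)\|^2\ls\|\zeta(v_1)\|^2+\|\psi(v_1)\|^2+\mathcal I.
\]
\end{lemma}
\begin{proof}
Suppose $\rd_sYz=Wz+\Gamma$ and $p(s)\geq0$. Multiply by $2pYz$ and integrate. The boundary terms at $s_0$ have a favorable sign, so
\begin{equation}\label{Ymult}
2\frac d{dv}\int pWz^2+\int p'(Yz)^2\leq\int\big(F_spW+Y(pW)\big)z^2+2\int p|\Gamma||Yz|.
\end{equation}
Take $p=2/s_0-1/s$. With $z=\psi$, Gr\"onwall's lemma gives the case $j=0$, and the same bound for $\int\|s^{-1}\zeta\|^2dv$. With $z=\zeta$ we have $\Gamma=(YW+F_sW)\psi$, so $\|s\Gamma\|^2\ls\|s^{-1}\psi\|^2+v^{-3/2}\|\psi\|^2$. This gives the estimate for $\zeta$.

For $j\geq1$ let $\psi_j=\rd_s^j\psi$. Differentiating the equation $j-1$ times gives
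\[
\big|2\rd_v\psi_j+F\psi_{j+1}+jF_s\psi_j-\psi_{j-1}\big|\ls s^{-2}\sum_{i<j}|\psi_i|.
\]
Multiply by $\psi_j$ and integrate. The boundary term $\frac12(\psi_{j-1}^2-F\psi_j^2)(s_0)$ is non-negative, so
\[
\frac d{dv}\|\psi_j\|^2+c\|s^{-1}\psi_j\|^2\leq C\sum_{i<j}\|s^{-1}\psi_i\|^2+Cv^{-7/4}\|\psi_j\|^2.
\]
We conclude by induction on $j$.
\end{proof}

The next lemma transfers any polynomial decay rate from $[s_1,s_2]$ to a neighborhood of the horizon.

\begin{lemma}\label{redshift}
With norms on $[s_0,s_2]$, any smooth $\psi$ satisfies
\[
\|\psi(v)\|_{H^1}^2\ls e^{-c(v-v_1)}\|\psi(v_1)\|_{H^1}^2+\sup_{v_1\leq v'\leq v}e^{-c(v-v')}\big(\|\psi(v')\|_{L^2(s_1,s_2)}^2+\|P\psi(v')\|^2\big).
\]
\end{lemma}
\begin{proof}
Since $D(s_0)<0<D(s_2)$, multiplication by $\psi_s$ gives $\frac d{dv}\|\psi_s\|^2+\frac12\int D'\psi_s^2\leq\|W_M\psi+P\psi\|\|\psi_s\|$. Use $\|\psi\|\leq(s_2-s_0)\|\psi_s\|+C\|\psi\|_{L^2(s_1,s_2)}$ and the smallness of $s_2-s_0$, and integrate in $v$.
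\end{proof}

\section{Linear estimates for data with large support}
For real $f\in C_c^\infty([s_0,\infty))$, let $\psi(t)=U(t)f$ be the solution of $P\psi=0$ after an advanced time $t\geq0$, vanishing for large $s$. Equivalently,
\[
\rd_t\psi=\mathcal G\psi:=-\tfrac12D\psi_s-\tfrac12\int_s^\infty W_M\psi,\qquad\psi(0)=f.
\]
If $f$ is supported in $s\leq R'$, then $\psi(t)$ is supported in $s\leq R'+t$.

\subsection{The Green's function}
On $s>r_+(M)$ define $x$ by $dx/ds=1/D$ and $x(R_0)=R_0$. We write $x'=x(s')$ and $x_1=x(s_1)$. In terms of the static time $t_*=t-x$, the equation is $\rd_{t_*}^2\psi+H\psi=0$, where $H=-\rd_x^2+V$ and $V=DW_M>0$.

For $\Im\omega>0$ let $G(\omega;x,x')$ be the kernel of $(H-\omega^2)^{-1}$. The transform $\hat\psi=\int_0^\infty e^{i\omega t}\psi\,dt$ solves $(D\hat\psi')'-2i\omega\hat\psi'-W_M\hat\psi=2f'$, and $e^{-i\omega x}\hat\psi\in L^2(dx)$. Hence
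\begin{equation}\label{hat}
\hat\psi(\omega,s)=-2\int_{r_+}^\infty e^{i\omega(x-x')}G(\omega;x,x')f'(s')\,ds',\qquad G=\frac{u_-(x_<)u_+(x_>)}{u_+\rd_xu_--u_-\rd_xu_+}.
\end{equation}
Here $u_\pm$ solve $Hu=\omega^2u$ and decay at $\pm\infty$, and $x_<,x_>$ are the minimum and maximum of $x,x'$.

We normalize $u_-\sim e^{-i\omega x}$ at $-\infty$. As $V$ decays exponentially there, Volterra iteration extends $u_-$ holomorphically to $\Im\omega>-c$. Since $s_1$ is close to $r_+$, it also gives
\begin{equation}\label{u-}
|e^{i\omega x}u_--1|\leq\tfrac12,\qquad\Lambda_-:=\rd_xu_-/u_-=-i\omega+O(1)\qquad(x\leq x_1).
\end{equation}
Note that $e^{ix}u_-(1,x)=u_M(s)$. By complex conjugation it suffices to consider $\Re\omega\geq0$. Let $k=\sqrt{\omega^2-1}$, which lies in the closed first quadrant when $\omega$ does.

\begin{lemma}\label{riccati}
Let $-\pi/8\leq\arg k\leq5\pi/8$ and $X\geq C(1+|k|^{-2})$, with $C$ large. On the sector $\{x:|\arg(x-X)|\leq\pi/4\}$ the function $\Lambda_+=\rd_xu_+/u_+$ continues holomorphically in $(\omega,x)$, and $|\Lambda_+-ik|\ls|kx|^{-1}$.
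\end{lemma}
\begin{proof}
Since $x=s+2M\log s+O(1)$, the function $V$ is holomorphic on the sector, with $V-1=O(1/|x|)$. The Riccati equation for $\Theta=\Lambda_+-ik$ follows from
\[
\Theta(x)=-\int_{x+e^{i\pi/4}\RR_+}e^{2ik(y-x)}\big(V-1-\Theta^2\big)(y)\,dy.
\]
On the ray, $|y|\geq|x|$ and $|e^{2ik(y-x)}|\leq e^{-c|k||y-x|}$. Hence the right side is a contraction on $\{|\Theta|\leq C'|kx|^{-1}\}$ when $|k|^2X$ is large. For $\Im k>0$ the solution $\exp\int(ik+\Theta)$ decays, so it is a multiple of $u_+$.
\end{proof}

We next estimate $G$ at real frequencies $\omega\geq0$, $\omega\neq1$. Fix a small $c_1>0$. Put $M_\omega=M(2\omega^2-1)$ and $Q=k^2+2M_\omega/s$. Define $\fa(s)=1+|Q|^{-1/4}$ if $|\omega-1|\leq c_1$, and $\fa=1$ otherwise. Direct integration gives
\begin{equation}\label{a.int}
\int_{r_+}^R\fa^2ds\ls R\min(R^{1/2},1+|k|^{-1}).
\end{equation}

\begin{lemma}\label{green}
If $s\geq s_1$ or $\omega\geq\frac12$, then
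\begin{equation}\label{G.bound}
|G(\omega;x,x')|\ls\jp\omega^{-1}\fa(s)\fa(s').
\end{equation}
If $s,s'\geq s_1$ and $\omega\leq\frac12$, then $|\Im G|\ls\omega$. For $\omega>0$,
\begin{equation}\label{G.R}
G=\frac i{2\omega}u_-(\omega,x_<)\big[u_-(-\omega,x_>)+\Rf(\omega)u_-(\omega,x_>)\big],\qquad|\Rf|\leq1.
\end{equation}
For $\omega$ near $1$ we have $|u_-|\ls s^{1/4}$ when $s\leq c|k|^{-2}$. Finally, there are constants $\Rf_0$, $\alpha\neq0$ and $\gamma_M$, continuous in $M$ and with $|\gamma_M|<1$, such that for $E=1-\omega$ small
\begin{equation}\label{R.exp}
\Rf(\omega)=\Rf_0-i\alpha^{-2}1_{E>0}\sum_{n\geq1}\gamma_M^{\,n-1}e^{2\pi inM/\sqrt{2E}}+O(|E|^{1/3}).
\end{equation}
\end{lemma}
\begin{proof}
The current $J(u)=\Im(\bar u\,\rd_xu)$ is independent of $x$, and $J(a\bar u_-+a'u_-)=\omega(|a|^2-|a'|^2)$. We have $J(u_+)\geq0$: for $\omega<1$ the solution $u_+$ is real, and for $\omega>1$ this follows from Lemma~\ref{riccati}. So for $\omega>0$ we may normalize $u_+=\bar u_-+\Rf u_-$ with $|\Rf|\leq1$. This is \eqref{G.R}.

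\emph{Frequencies $\omega\leq1-c_1$.} The Wronskian is also non-zero at $\omega=0$, since $u_-$ is then positive and increasing. It is thus non-zero on a complex neighborhood of $[0,1-c_1]$. There $\Re\Lambda_+\leq-c$ for $x\geq X$. So $|u_+|$ decreases, and the second solution $u_+\int_X^xu_+^{-2}$ is $O(1/|u_+|)$. Hence $G$ is bounded for $x,x'\geq x_1$ on this neighborhood. As $G(0)$ is real, $\Im G=O(\omega)$ for real $\omega$. The rest of \eqref{G.bound} follows from \eqref{u-} and \eqref{G.R}.

\emph{Frequencies $\omega\geq1+c_1$.} Volterra iteration gives $|u_-|+\omega^{-1}|\rd_xu_-|\ls1$ up to a point beyond which $V<1$. From there on, apply Gr\"onwall's lemma to $|\rd_xu_-|^2+(\omega^2-V)|u_-|^2$, using $\rd_xV\in L^1$. Thus $|u_-|\ls1$, and \eqref{G.R} gives \eqref{G.bound}.

\emph{Frequencies near $1$.} The function $z=D^{1/2}u$ solves $z_{ss}+(Q+O(s^{-2}))z=0$. If $\omega<1$, let $s_t=2M_\omega/|k|^2$ be the zero of $Q$ and put $s_*=s_t/2$. If $\omega\geq1$, put $s_*=\infty$. On $[s_1,s_*]$ we have $Q\gtrsim1/s$. The functions $Z_\pm=Q^{-1/4}e^{\pm iS}$, where $S=\int_0^sQ^{1/2}$, solve another equation of the same form. Write
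\[
(z,z_s)=a_+(Z_+,Z_+')+a_-(Z_-,Z_-').
\]
Then $a'=\mathcal Ma$, where the entries of $\mathcal M$ have the form $\pm\frac i2qQ^{-1/2}e^{ijS}$ with $q=O(s^{-2})$ and $j\in\{0,\pm2\}$. Thus $|\mathcal M|\ls s^{-3/2}$, which proves $|u_-|\ls Q^{-1/4}$ on $[s_1,s_*]$.

For $s\leq|k|^{-4/3}$ we have $|\rd_\omega S|\ls s^{3/2}$ and $|\rd_\omega(qQ^{-1/2})|\ls s^{-1/2}$. Hence $|\mathcal M(\omega)-\mathcal M(1)|\ls|k|^2$ there. Splitting the integral of $\mathcal M$ at $|k|^{-4/3}$, we find that the coefficients of $u_-$ satisfy
\begin{equation}\label{alpha}
a_\pm(s_*)=\alpha_\pm+O(|k|^{2/3}),
\end{equation}
where $\alpha_\pm$ are their values for $\omega=1$. Conservation of the current gives $|\alpha_-|^2-|\alpha_+|^2=1$.

For $\omega>1$, \eqref{G.bound} follows at once, and $u_+$ has $a_-(s_*)=0$ by Lemma~\ref{riccati}. For $\omega<1$, put $y=s/s_t\geq\frac12$ and $\Lambda=2M_\omega/|k|$. The equation becomes
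\[
z_{yy}=\big[\Lambda^2(1-1/y)+O(y^{-2})\big]z.
\]
Olver's theorem on a simple turning point \cite[Chapter 11, Theorem 3.1]{Olv74} approximates two solutions and their derivatives by Airy functions, with error $O(\Lambda^{-1})$ relative to the Airy envelopes, provided the error-control function has bounded variation. This holds uniformly here: its derivative is $O(|y-1|^{-1/2})$ near $1$ and $O(y^{-2})$ at infinity. With $e(s)=\exp\int_{s_t}^{\max(s,s_t)}|Q|^{1/2}$, we obtain solutions satisfying
\[
|z_1|\ls|Q|^{-1/4}/e(s),\qquad|z_2|\ls|Q|^{-1/4}e(s)\qquad(s\geq s_*).
\]
Up to $O(|k|)$, their coefficients $a_\pm(s_*)$ are those of $Q^{-1/4}\cos(S(s_t)-S-\frac\pi4)$ and $Q^{-1/4}\sin(S(s_t)-S-\frac\pi4)$. Therefore $D^{1/2}u_-=O(1)z_1+O(1)z_2$ and $D^{1/2}u_+=O(1)z_1$. Since $e$ is non-decreasing, \eqref{G.bound} follows.

We have $S(s_t)=\pi M_\omega/|k|=\pi M/\sqrt{2E}+O(|k|)$. So in both cases $u_+$ satisfies $a_-(s_*)=\mathcal Ea_+(s_*)$, with $\mathcal E=-i1_{E>0}e^{2\pi iM/\sqrt{2E}}+O(|k|)$. Inserting $u_+=\bar u_-+\Rf u_-$ and \eqref{alpha} gives
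\[
\Rf+O(|k|^{2/3})=\frac{\mathcal E\bar\alpha_--\bar\alpha_+}{\alpha_--\mathcal E\alpha_+}=-\frac{\bar\alpha_+}{\alpha_-}+\frac{\mathcal E}{\alpha_-^2(1-\mathcal E\alpha_+/\alpha_-)}.
\]
This is \eqref{R.exp}, with $\alpha=\alpha_-$ and $\gamma_M=-i\alpha_+/\alpha_-$.
\end{proof}

In the next lemma, $\tau$ is the time that a wave of frequency $\omega$ needs to leave $\{s\leq L\}$ for good.

\begin{lemma}\label{continuation}
Let $f$ be supported in $s\leq L$, with $L\geq R_0$, and put $\tau=(L+|k|^{-2})(1+|k|^{-1})$. For real $\omega\neq\pm1$ and all $n$,
\[
\|\rd_\omega^n\hat\psi(\omega)\|_{L^2(s_1,L)}\ls_n\jp\omega^{-1}L^{3/2}\tau^n\|f\|_{H^1}.
\]
\end{lemma}
\begin{proof}
Fix $\omega_0\geq0$, and evaluate $k,\tau,\fa$ at $\omega_0$. Let $X=C(L+|k|^{-2})$. On $[x_1,X]$, $G(\omega)$ is the Green's function for the boundary conditions $\rd_xu=\Lambda_\mp(\omega)u$. It therefore solves $G(\omega)=G(\omega_0)+G(\omega_0)\mathcal BG(\omega)$, where $\mathcal B$ is the measure
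\[
(\omega^2-\omega_0^2)\,dx+\big(\Lambda_+(\omega)-\Lambda_+(\omega_0)\big)\delta_X-\big(\Lambda_-(\omega)-\Lambda_-(\omega_0)\big)\delta_{x_1}.
\]
By \eqref{u-}, Lemma~\ref{riccati} and Cauchy's estimate, $|\rd_\omega\Lambda_\pm|\ls1+|k|^{-1}$ for $|\omega-\omega_0|\leq c\min(1,|k|^2)$. With \eqref{a.int} and $\fa^2|_{x=X}\ls1+|k|^{-1}$, we get $\jp{\omega_0}^{-1}\int\fa^2d|\mathcal B|\ls\tau|\omega-\omega_0|$. The Neumann series thus continues $G$ holomorphically to $|\omega-\omega_0|\leq c/\tau$, with the bound \eqref{G.bound}. For $x'<x_1$, use $G(x,x')=G(x,x_1)u_-(x')/u_-(x_1)$.

On this disc the factor $e^{i\omega(x-x')}$ is bounded for $s,s'\in[s_1,L]$. For $x'<x_1$ we lose at most $e^{2c|x'|}$, which lies in $L^2(ds')$ if $c$ is small. Now apply \eqref{hat}, \eqref{a.int} and Cauchy's estimate.
\end{proof}

\subsection{Boundedness and local decay}
\begin{prop}\label{bounded}
Let $\psi=U(t)f$, with $f$ supported in $s\leq R'$. Then, for $1\leq j\leq3$,
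\begin{gather}
\int_0^\infty\|\psi\|_{L^2(s\leq R)}^2dt\ls R^{3/2}\|f\|_{H^1}^2,\label{smoothing}\\
\|\psi(t)\|_{H^j}\ls\|f\|_{H^j},\qquad\sup_s|\rd_t\psi|\ls(1+R'/\jp t)^{1/2}\|f\|_{H^2}.\label{U.bounded}
\end{gather}
\end{prop}
\begin{proof}
On the horizon for $t\leq0$, prescribe $f(r_+)$ times a fixed cutoff which equals $1$ at $t=0$ and vanishes for $t\leq-1$. Solving backwards extends $\psi$ to a solution of $\rd_{t_*}^2\psi+H\psi=0$ on $\RR^2$, with energy $\ls\|f\|_{H^1}^2$.

The operator $H$ has no eigenvalues, since no solution is square integrable at $-\infty$. By Lemma~\ref{green}, $\sqrt H$ has absolutely continuous spectrum, with density $\frac{2\omega}\pi\Im G$. Kato's smoothing theorem \cite{Kat66} then bounds $\int\|K\psi\|^2dt_*$ by a constant times the energy times $\sup_\omega\omega^{-1}\|K\Im G(\omega)K\|$. For $K=1_{s_1\leq s\leq R}$, this supremum is $\ls R^{3/2}$ by Lemma~\ref{green} and \eqref{a.int}. Integrating the differential inequality in the proof of Lemma~\ref{redshift} covers $s\leq s_1$, and \eqref{smoothing} follows.

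Summing over dyadic $R$ gives $\int_0^\infty\|s^{-1}\psi\|^2dt\ls\|f\|_{H^1}^2$, so Lemma~\ref{energy} yields the $H^j$ bounds. For $t\leq1$, we have $|\zeta|\leq\int W_M|\psi|\ls R'^{1/2}\|f\|_{H^1}$. For $t\geq1$, \eqref{Ymult} with $p=s$ gives $\int_0^t\|\zeta\|^2\ls(R'+t)\|f\|_{H^1}^2$. Hence $\|\zeta\|^2\ls(1+R'/t)\|f\|_{H^1}^2$ at some earlier time, and so also at time $t$ by Lemma~\ref{energy}. Since $\zeta_s=W_M\psi$ and $2\psi_t=\zeta-D\psi_s$, Sobolev embedding finishes the proof.
\end{proof}

From now on we write
\[
w=\jp t^{-1/3}+\frac{R+R'}{\jp t},\qquad\bar w=\jp t^\nu w,\qquad[\psi]_R=\sup_{s_1\leq s\leq R}\big(|\psi|+|\rd_t\psi|\big).
\]

\begin{prop}\label{decay}
If $f$ is supported in $s\leq R'$, then
\begin{align}
\|U(t)f\|_{L^2(s\leq R)}&\ls\jp t^{2\nu}\min(1,wR^{3/4})\min(1,wR'^{3/4})\|f\|_{H^3},\label{decay1}\\
[U(t)f]_R&\ls_R\jp t^\nu w\|f\|_{H^3}.\label{decay2}
\end{align}
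\end{prop}
\begin{proof}
Let $\|f\|_{H^3}=1$. If $\bar w\geq c$, both bounds follow from \eqref{U.bounded}. So fix $t$ with $\bar w$ small; in particular $R+R'\ls t$.

Let $\hat\kappa(\omega)=\chi_0((\omega^2-1)/\bar w^2)$, where $\chi_0\in C_c^\infty((-2,2))$ equals $1$ on $[-1,1]$. Extend $\psi$ by zero to negative times, and split it as $\psi^{lo}+\psi^{hi}$ with $\psi^{lo}=\kappa*\psi$. On the support of $1-\hat\kappa$ we have $|k|\geq\bar w$. There Lemma~\ref{continuation} applies with $L=R+R'$ and $\tau\ls t^{1-\nu}$. By Plancherel's theorem, $\psi^{hi}=O(t^{-\infty})$ in $L^2([t,t+1]\times[s_1,R])$. Moreover $\rd_t^j\psi=U\mathcal G^jf$ is $O(R'^j)$ in $H^1$ for $j\leq2$, and $\rd_t^j\psi^{lo}$ is $O(1)$ in $H^1$. Interpolation gives
\begin{equation}\label{hi}
[\psi^{hi}(t)]_R=O(t^{-\infty}).
\end{equation}

We now bound $\|\psi^{lo}(t)\|_{L^2(s_1,R)}$ in four ways.
\begin{itemize}
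\item It is $\ls1$, by \eqref{U.bounded}.
\item It is $\ls\bar wR^{3/4}$, by \eqref{smoothing} and $\|\kappa\|_{L^2}\ls\bar w$.
\item It is $\ls\bar w^2(RR')^{3/4}$, since $\|\hat\psi(\omega)\|_{L^2(r_+,R)}\ls(RR')^{3/4}$ on the support of $\hat\kappa$ by \eqref{G.bound}.
\item It is $\ls\bar wR'^{3/4}$. Indeed $P\psi^{lo}=2\kappa f'$, so the energy identity for $\rd_t$ on $s>r_+$ gives
\[
\|\psi^{lo}(t)\|_{L^2(s>r_+)}^2\ls\iint_{s>r_+}|\kappa f'||\rd_t\psi^{lo}|\ls\bar w\,\|\hat\kappa\hat\psi\|_{L^2_\omega L^2(r_+,R')}\ls\bar w^2R'^{3/2}.
\]
\end{itemize}
This proves \eqref{decay1} on $[s_1,R]$, and Lemma~\ref{redshift} covers $s\leq s_1$.

On the support of $\hat\kappa$, the ODE for $\hat\psi$ gives $\sup_{[s_1,R]}|\hat\psi|\ls_R\|\hat\psi\|_{L^2(s_1,R)}+1$. Now \eqref{decay2} follows from \eqref{hi}, \eqref{smoothing} and the Cauchy--Schwarz inequality in $\omega$.
\end{proof}

\subsection{The linear tail}
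Define
\begin{equation}\label{L.def}
\LL_M(f)=-\frac{2(2\pi M)^{1/3}e^{i\pi/4}}{\sqrt{6\pi}\,\alpha^2}\int_{r_+}^\infty e^{-2ix}u_M(s)f'(s)\,ds.
\end{equation}
Then $|\LL_M(f)|\ls R'^{3/4}\|f\|_{H^1}$ if $f$ is supported in $s\leq R'$. The map is onto $\mathbb C$, because $f'$ is arbitrary near $r_+$, where the argument of $e^{-2ix}u_M$ rotates.

\begin{prop}\label{tail}
If $f$ is supported in $s\leq R'$ and $R'\leq t^{8/15}$, then
\[
\big[U(t)f-\Re\big(\LL_M(f)u_M\TT_M(t)\big)\big]_R\ls_Rt^{-5/6}R'^{3/4}\big(t^{-1/40}+\min(1,R'^{3/2}t^{-2/3})\big)\|f\|_{H^3}.
\]
In particular $[U(t)f]_R\ls_Rt^{-5/6}R'^{3/4}\|f\|_{H^3}$.
\end{prop}
\begin{proof}
We may take $t$ large and $R'^{3/4}\|f\|_{H^3}=1$. Here $\bar w\sim t^{-1/3+\nu}$. By \eqref{hi}, it suffices to study $\psi^{lo}=\frac1\pi\Re\int_0^\infty e^{-i\omega t}\hat\kappa\hat\psi\,d\omega$. By \eqref{hat} and \eqref{G.R}, $\hat\psi=I_0+\Rf I$, where $I_0$ comes from the first term of \eqref{G.R} and
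\[
I=-\frac i\omega e^{i\omega x}u_-(\omega,x)\int_{r_+}^\infty e^{-i\omega x'}u_-(\omega,x')f'(s')\,ds'.
\]

Let $\omega_0$ lie in the support of $\hat\kappa$. Then $R'\ll|k|^{-2}$, so $|u_-(\pm\omega_0)|\ls s^{1/4}$ for $s\leq R+R'$. Variation of constants from $x_1$ and Gr\"onwall's lemma extend this bound, for $s\geq s_1$, to complex $\omega$ with $|\omega-\omega_0|\leq cR'^{-3/2}$. With \eqref{u-}, it follows that $I$ and $I_0$ are bounded on this disc. Hence
\begin{equation}\label{I.der}
|\rd_\omega^jI|+|\rd_\omega^jI_0|\ls_jR'^{3j/2}\leq t^{4j/5}.
\end{equation}
Therefore $I_0+\Rf_0I$ contributes $O(t^{-\infty})$. The error term in \eqref{R.exp} contributes $O(\bar w^{8/3})=O(t^{-8/9+3\nu})$. The terms $n>t^\nu$ of the series contribute $O(t^{-\infty})$.

For $n\leq t^\nu$ we must evaluate $\int_0^\infty e^{i\Phi}\hat\kappa I\,dE$, where $\Phi=Et+2\pi nM(2E)^{-1/2}$. The only critical point is $E_n=\frac12(2\pi nM/t)^{2/3}$. We have $\hat\kappa=1$ near it, and
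\[
\Phi(E_n)=\tfrac32(2\pi nM)^{2/3}t^{1/3},\qquad\Phi''(E_n)=3t^{5/3}(2\pi nM)^{-2/3}.
\]
Cut off smoothly at $|E-E_n|\sim t^{-5/6+\nu}$. Outside this window we have $|\Phi'|\gtrsim\min(t,\Phi''(E_n)|E-E_n|)$, and $|\Phi'|\sim nE^{-3/2}$ for $E\leq E_n/2$. Each integration by parts gains at least $t^{-\nu}$, with no boundary term at $E=0$. Inside the window, replace $I$ by its value at $E_n$ and $\Phi$ by its quadratic Taylor polynomial. By \eqref{I.der} and $|\Phi'''|\ls t^{7/3}$, the error is $O(t^{-13/15+2\nu})$. Thus
\[
\int_0^\infty e^{i\Phi}\hat\kappa I\,dE=\sqrt{2\pi/3}\,(2\pi nM)^{1/3}t^{-5/6}e^{i\Phi(E_n)+i\pi/4}I|_{E=E_n}+O(t^{-13/15+2\nu}).
\]
Finally, $I|_{E=E_n}-I|_{E=0}=O(n^{2/3}\min(1,R'^{3/2}t^{-2/3}))$. Summing over $n$ gives the claim for $\psi$. For $\rd_t\psi$, replace $I$ by $-i\omega I$ and use
\begin{equation}\label{T.der}
\TT_M'+i\TT_M=O(t^{-3/2}).\qedhere
\end{equation}
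\end{proof}

\subsection{Outgoing data}
Fix $\chi_1\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\mathbb Z}\chi_1(2^js)=1$ for $s>0$.

\begin{prop}\label{outgoing}
Let $f=\chi_1(s/R')f^+$ with $R'\geq4R_0$. Suppose that $\|f^+\|_{H^3(\RR)}\leq1$ and that $f^+$ has Fourier support in $\{|\xi|\geq1+w'\}$, where $R'^{-1/2+\nu}\leq w'\leq1$. Then $\LL_M(f)=O(R'^{-\infty})$, and:
\begin{enumerate}[(a)]
\item If $R\leq R'/4$, then $\|U(t)f\|_{L^2(s\leq R)}+[U(t)f]_R=O(R'^{-\infty})$ for all $t\geq0$.
\item If $w\leq\jp t^{-2\nu}w'$, then $\|U(t)f\|_{L^2(s\leq R)}=R\cdot O(R'^{-\infty})$.
\end{enumerate}
\end{prop}
\begin{proof}
We may take $R'$ large. Let $Hu=\omega^2u$ on $R'/4\leq s\leq4R'$, with $\omega\geq0$ and with $u$ of unit $L^2$ norm there. We say that $u$ is \emph{$p$-slow} if
\[
e^{-i\omega x}u=e^{i\xi_0s}B,\qquad\xi_0\in[-1,1],\qquad\|\rd_s^jB\|_{L^2(R'/2,2R')}\ls_jp^j\quad\text{for all }j.
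\]
The Fourier support of $f^+$ is at distance at least $w'$ from $\pm\xi_0$. So if $R'^{-1}\leq p\ls R'^{-\nu}w'$, Plancherel's theorem gives, for all $j$,
\begin{equation}\label{pairing}
\Big|\int e^{-i\omega x}uf'\,ds\Big|=\Big|\int\chi_1(s/R')\,\rd_s(e^{i\xi_0s}B)f^+ds\Big|\ls_j(p/w')^j\ls R'^{-j\nu}.
\end{equation}

If $|k|\leq\frac12$, then \emph{every} solution is $p$-slow with $p=|k|+R'^{-1/2}$ and $\xi_0=-1$. Indeed $|\rd_x^j(\omega^2-V)|\ls p^{2+j}$ and $|\rd_s^{j+1}(\omega x-s)|\ls p^{2+j}$, so this is the interior estimate for the ODE at the scale $1/p$. Taking $u=u_-(1,\cdot)$ proves the claim on $\LL_M$.

Next, $u_+$ is $R'^{-1/2}$-slow at \emph{every} frequency. For $|k|^2R'\leq C$ we have just seen this. Otherwise we use Lemma~\ref{riccati}, with Cauchy's estimates in $x$. If $k$ is real, take $\xi_0=k-\omega\in[-1,0]$. Then $\rd_s^{j+1}\log B=O(R'^{-1/2-j})$. If $k$ is imaginary, take $\xi_0=-\omega$. Then $|\rd_s^jB(s)|\ls|k|^j|B(s)|\leq|k|^je^{-c|k|R'}|B(s-R'/4)|$, and $|k|^je^{-c|k|R'}\ls R'^{-j}$.

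In case (a), $G(\omega;x,\cdot)$ is a multiple of $u_+$ on $s'\geq R'/4$. By \eqref{hat}, \eqref{G.bound} and \eqref{pairing}, $\psi=O(R'^{-\infty})$ in $L^2(\RR_+\times[s_1,R])$. We conclude by interpolation, as for \eqref{hi}, and by Lemma~\ref{redshift}.

In case (b) we have $R+R'\ls t$. By (a) and \eqref{hi}, it suffices to bound $\psi^{lo}$ on $[s_1,R]$. Define $\psi^{adv}$ by replacing $G(\omega)$ with $G(-\omega)=\overline{G(\omega)}$ in \eqref{hat}. The function $G$ is the transform of a fundamental solution supported in $t_*\geq|x-x'|$, so $\psi^{adv}$ vanishes for positive times. Its space-time $L^2$ norm is $\ls(RR')^{3/4}$, and $\kappa$ decays rapidly at the scale $\bar w^{-2}\ls t^{2/3}$. Hence $\kappa*\psi^{adv}(t)=O(t^{-\infty})$. The transform of $\kappa*(\psi-\psi^{adv})$ involves only $\Im G(\omega;x,\cdot)$ with $|k|\ls\bar w$. This function solves the homogeneous equation, so \eqref{pairing} applies with $p\ls\bar w+R'^{-1/2}\ls R'^{-\nu}w'$.
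\end{proof}

\section{Nonlinear stability and energy decay}
\subsection{Bootstrap assumptions and estimates on the metric}
Let $\ep_1=K\ep$, where $K$ is a large constant chosen below and $\ep_0\ll K^{-2}$. Implicit constants in this section do not depend on $K$. Put
\[
b(v,s)=\min\Big(v^{-2/3}s^{3/4},\ v^{-1/3}+\frac sv\Big),\qquad\mu(v,s)=\ep_1^2\Big(v^{-1/3}+\frac sv\Big)^2.
\]
We assume that, for $1\leq v\leq T$, we have $\frac12\leq r/s,\,r_s\leq2$ and
\begin{align}
\|\psi\|_{H^N}+\|\zeta\|&\leq\ep_1,\label{B1}\\
\|\psi\|_{H^1(s\leq R)}&\leq\ep_1v^\delta b(v,R)\qquad\text{for all }R.\label{B2}
\end{align}
These assumptions hold for $T$ near $1$. By interpolation, $\|\psi\|_{H^3(s\leq R)}\la\ep_1b(v,R)$.

From \eqref{B1} and \eqref{system} we get $|\varpi-M_0|\ls\ep_1^2$, and then $\|\zeta\|_{H^1}+\|rY\phi\|_{H^1}\ls\ep_1$. We now differentiate \eqref{KG}, the equation for $\varpi_s$, and the identities $(\lambda r_s)_s=-\lambda r\phi_s^2$ and $Yr=\DD/(\lambda r_s)$. Since $H^N\subset C^{N-1}$, induction shows that $s\phi$, $sY\phi$, $r_s$, $\varpi$ and $Yr$ have bounded $s$-derivatives up to order $N-1$. By \eqref{KG} and \eqref{curv},
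\begin{equation}\label{high.coef}
\sum_{2\leq i\leq N}|\rd_s^iF|\ls s^{-2},\qquad|YW|+\sum_{i\leq N-1}|\rd_s^i(W-1)|\ls s^{-3}.
\end{equation}

By \eqref{gauge}, both $r_s-1$ and $r-s$ vanish somewhere in $\ell\leq r\leq2\ell$. On a shell $s\sim R$, the oscillation of $\log r_s=-\beta-\log\lambda$ is $\la\ep_1^2b(v,R)^2/R$. Summing over the dyadic shells between $\ell$ and $s$, and integrating once more, we get
\begin{equation}\label{r.est}
|r_s-1|\la\mu/s,\qquad|r-s|\la\mu\qquad(s\leq8R_0v).
\end{equation}

In particular, $\DD(v,\cdot)$ has a unique zero. It lies close to $r_+(M_0)$, and $\DD_s>0$ there. Let $\MA(v)$ be the value of $\varpi$ on this apparent horizon. The apparent horizon is tangent to $Y+a\rd_s$, where $a=2Y\varpi/(r\DD_s)$. By \eqref{system}, $Y\varpi\geq0$ and $\varpi_s\geq0$ wherever $\DD\geq0$. Hence \emph{$\MA$ is non-decreasing}. Moreover, for $R\geq R_0$,
\begin{equation}\label{mass.norm}
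\|\psi\|_{H^1(R_0\leq s\leq R)}^2\ls\varpi(v,R)-\MA(v)\ls\|\psi\|_{H^1(s\leq R)}^2.
\end{equation}

\begin{lemma}\label{metric}
Fix $v\leq T$ and $M$ with $|M-\MA(v)|\la\ep_1^2v^{-2/3}$. Then $h:=F-D_M=h_1+h_2$, where for $s\leq8R_0v$
\begin{equation}\label{h.est}
|h_1|+s|\rd_sh_1|\la\frac\mu s,\qquad|h_2|+|\rd_sh_2|\la\frac{\ep_1^2b}{s^2}\ls\frac\mu s,\qquad|W-W_M|\la\frac\mu{s^3}.
\end{equation}
The $s$-derivatives of $h_1$ and $h_2$ up to order $N$ are bounded there.
\end{lemma}
\begin{proof}
We have $|\varpi-M|+s^2\phi^2\la\mu$. With \eqref{r.est}, this gives the bound on $W-W_M$. Set
\[
h_2=\int_s^\infty2(1+\lambda^{-1})\phi Y\phi\,ds'.
\]
Its bounds follow from \eqref{B2} and $\|rY\phi\|_{H^1}\ls\ep_1$, because $b/s$ is non-increasing in $s$ and $b/s\ls v^{-2/3}$. The function $\rd_s^2h_1$ equals the right side of \eqref{curv} minus $D''$. Hence
\begin{equation}\label{h''}
\int_{s\sim R}|\rd_s^2h_1|\,ds\la\frac{\mu(v,R)}{R^2}+\frac{\ep_1^2b(v,R)}{R^3}\ls\frac{\mu(v,R)}{R^2}.
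\end{equation}

The gauge determines the two constants of integration. On $\ell\leq r\leq2\ell$, \eqref{r.est} gives
\[
h=2\rd_v|_rs+\frac{\DD}{\lambda r_s^2}-D(s)=2\rd_v|_r(s-r)+O(v^{C\delta}\mu/\ell).
\]
Differentiating \eqref{gauge} in $v$ gives $|\int\chi^{(i)}(r/\ell)\,\rd_v|_r(s-r)\,dr|\la\mu\ell/v\ls\mu$ for $i=0,1$. Therefore $|\int\chi^{(i)}(r/\ell)h_1\,dr|\la\mu$. By \eqref{h''} and \eqref{r.est}, on this interval
\[
h_1=a_0+a_1r/\ell+O(\ep_1^2|a_1|+v^{C\delta}\mu/\ell),\qquad\ell\,\rd_sh_1=a_1+O(v^{C\delta}\mu/\ell),
\]
for some constants $a_0,a_1$. Since $\int\chi=1$, $\int\chi'=0$ and $\int y\chi'(y)dy=-1$, we conclude that $|a_0|+|a_1|\la\mu/\ell$. Now integrate \eqref{h''} twice, starting from $s\sim\ell$. For $s\leq\ell$ we use $\mu\sim\ep_1^2v^{-2/3}$, and for $s\geq\ell$ we use $\mu/s^2\sim\ep_1^2v^{-2}$. This gives the bound on $h_1$. The last assertion follows from the bounds leading to \eqref{high.coef}.
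\end{proof}

Apply the lemma with $M=\MA(v)$. We find that $F(v,s_0)<0$ and $F\leq2$. Outgoing null curves satisfy $ds/dv=F/2$, so $\psi$ is supported in $s\leq R_0v$. For $s\leq8R_0v$ we also have
\[
|h_s|\ls\ep_1^2v^{C\delta}\big(v^{-1/3}s^{-2}+v^{-1}s^{-1}\big)\ls\ep_1^2\big(s^{-2}+v^{-7/4}\big).
\]
With \eqref{high.coef}, this shows that \emph{Lemma~\ref{energy} applies to the nonlinear solution}. In the same region,
\begin{equation}\label{F.far}
|F-1|+|r_s-1|+s|F_s|\ls s^{-1+C\delta}.
\end{equation}

\subsection{Propagation estimates in the far region}
Fix a smooth non-decreasing function $\theta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, with $\sqrt{\theta'}$ smooth. Put $\tilde\psi=\theta(s/R_0)\psi$ and $\tilde\zeta=\theta(s/R_0)\zeta$, viewed as functions of $s\in\RR$. In this subsection $w>0$ is a free parameter. Let $\Pi_w^\pm$ be the Fourier multipliers with symbols
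\[
q_w^-(\xi)=1-\theta\Big(\frac{4(|\xi|-1)}w\Big),\qquad q_w^+(\xi)=\theta\Big(\frac{|\xi|-1}w-2\Big).
\]
Thus $\Pi_w^-$ selects the incoming and slow waves, $|\xi|\leq1+w/2$. The operator $\Pi_w^+$ selects the fast outgoing waves, $|\xi|\geq1+3w$.

\begin{prop}\label{propagation}
There exists $w_0>0$ such that, for $0<w\leq w_0$ and $w^{-3}\leq v_0\leq v\leq T$,
\begin{align}
\|\Pi_w^-\tilde\psi(v_0)\|_{H^1(s\geq4wv_0)}&\ls\frac{\ep_1v_0^{C\delta}}{w^2v_0},\label{slow}\\
\varpi(v,wv/4)-\MA(v_0)&\ls\|\psi(v_0)\|_{H^1(s\leq128wv_0)}^2+\frac{\ep_1^2v_0^{C\delta}}{wv_0}.\label{fast}
\end{align}
\end{prop}
\begin{proof}
In this proof $v$ ranges over $[1,T]$, and $\la$ allows a factor $(v+v_0)^{C\delta}$. Let $\rho=w(v+v_0)$. Then $\rho\geq(v+v_0)^{2/3}$ and $w\rho\geq\rho^{1/2}$. We cut off $F-1$ outside the support of $\psi$, so that the bounds on $F$ in \eqref{F.far} hold for all $s$.

Let $\Pi$ be either multiplier. Away from $y=0$, its kernel and the derivatives of its kernel are $O(|y|^{-1}\jp{wy}^{-\infty})$. So on a shell $s\sim R\geq\rho/4$, contributions from distances $\gtrsim R$ are $O(R^{-\infty})$. We include such errors in the bounds below without further mention.

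\emph{Step 1: the localized equations.} Let $\varphi=\Pi\tilde\psi$ and $z=\Pi\tilde\zeta$. For $s\geq\rho$, \eqref{KG} gives
\[
2\varphi_v+F\varphi_s=z+e_1,\qquad z_s=\varphi+e_2,
\]
where $e_1=[F,\Pi]\tilde\psi_s$ and $e_2=\Pi((W-1)\tilde\psi)$, up to the errors just mentioned. The first absolute moment of the kernel is $O(1/w)$, and $\rd_se_1=[F_s,\Pi]\tilde\psi_s+[F,\Pi]\tilde\psi_{ss}$. Put $b_R=\ep_1\min(1,R/v)$. By \eqref{B1}, \eqref{B2}, \eqref{high.coef} and \eqref{F.far}, on a shell $s\sim R\geq\rho$,
\begin{equation}\label{shell}
\|\varphi\|_{H^1}\la b_R,\qquad\|e_1\|_{H^1}\la w^{-1}R^{-2+C\delta}b_R,\qquad\|e_2\|_{H^1}\la R^{-3}b_R.
\end{equation}
We also have $\|z\|_{H^2(\RR)}\ls\ep_1$.

\emph{Step 2: the energy identity.} Let $\vartheta=\theta(s/\rho)$ and $\QQ=\int\vartheta(\varphi^2+\varphi_s^2)\,ds$. Integration by parts gives
\begin{equation}\label{Q'}
\QQ'=\int\vartheta_s\Big[\tfrac12(\varphi_s^2-z^2)-\Big(\frac s{v+v_0}+\frac{1-F}2\Big)(\varphi^2+\varphi_s^2)\Big]ds+\mathrm{Err},
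\end{equation}
where $\mathrm{Err}=\int\vartheta\big[\frac12F_s(\varphi^2-\varphi_s^2)+\varphi e_1+\varphi_s(\rd_se_1+e_2)-ze_2\big]ds$. We sum \eqref{shell} over dyadic $R\geq\rho$, estimating one factor either by $\QQ^{1/2}$ or by $b_R$. This gives
\begin{equation}\label{Err}
|\mathrm{Err}|\la\min\Big(\frac{\ep_1\QQ^{1/2}}{w\rho\,(\rho+v)},\ \frac{\ep_1^2}{wv^2}\Big)+\frac{\ep_1^2}{\rho^3}.
\end{equation}

\emph{Step 3: the sign of the flux.} On the support of $\vartheta_s$ we have $|1-F|\ls\rho^{-1+C\delta}\ll w$. So the coefficient of $\varphi^2+\varphi_s^2$ in \eqref{Q'} lies between $-2.1w$ and $-0.9w$. Put $Z=\vartheta_s^{1/2}z$. After integrating the cross terms by parts, $\int\vartheta_s(\rd_s^jz)^2=\|\rd_s^jZ\|^2+O(\ep_1^2\rho^{-3})$ for $j\leq2$. Since $\varphi=z_s-e_2$, for any constant $|a|\leq1$ we get
\[
\int\vartheta_s\big[\tfrac12(\varphi_s^2-z^2)-a(\varphi^2+\varphi_s^2)\big]ds=\int\xi^2(1+\xi^2)\Big(\frac{1-\xi^{-2}}2-a\Big)|\hat Z|^2\frac{d\xi}{2\pi},
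\]
up to an error $\la\ep_1^2\rho^{-3}$. As $w\rho\geq\rho^{1/2}$, the function $Z$ has Fourier support within $w/10$ of the support of the symbol, up to $O(\ep_1\rho^{-\infty})$ in $H^2$. On that set the velocity $\frac12(1-\xi^{-2})$ is at most $0.6w$ for $\Pi_w^-$, and at least $2.5w$ for $\Pi_w^+$. Write $\QQ_\pm$ for the two energies. We conclude that \emph{both $\QQ_-'$ and $-\QQ_+'$ are bounded above by the right side of \eqref{Err}}, in the sense of $\la$.

\emph{Step 4: slow waves.} We have $\QQ_-(1)=0$, and $\rho\sim wv_0$ for $v\leq v_0$. Integration gives
\[
\sup_{v\leq v_0}\QQ_-^{1/2}\ls\ep_1v_0^{C\delta}\Big(\frac{\log v_0}{w^2v_0}+\frac1{w^{3/2}v_0}\Big),
\]
which implies \eqref{slow}.

\emph{Step 5: fast waves.} Let $\mathcal X$ be the right side of \eqref{fast}. For $v\geq v_0$ we have $\rho^{-3}\leq w^{-1}v^{-2}$, so $\QQ_+(v)\geq\QQ_+(v_0)-C\mathcal X$. It remains to compare $\QQ_+$ with the mass. By \eqref{system} and \eqref{F.far}, $2\varpi_s=(1+O(s^{-1+C\delta}))(\psi^2+\psi_s^2)$. Hence, for $v\geq v_0$ and $s\geq\rho/4$,
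\begin{equation}\label{outer.mass}
2(M_0-\varpi(v,s))=\|\psi\|_{H^1(s,\infty)}^2+O(\ep_1^2v^{-1+C\delta}).
\end{equation}
In $\QQ_+(v)$ we may replace $\tilde\psi$ by $\theta(4s/\rho)\psi$. Since $|q_w^+|\leq1$, we get
\[
\QQ_+(v)\leq\|\theta(4s/\rho)\psi\|_{H^1}^2+C\mathcal X\leq2(M_0-\varpi(v,\rho/4))+C\mathcal X.
\]
At time $v_0$ we use $(q_w^+)^2+(q_{16w}^-)^2\geq1$, which gives
\[
\QQ_+(v_0)\geq\|\tilde\psi\|_{H^1}^2-\|\Pi_{16w}^-\tilde\psi\|_{H^1(\RR)}^2-\|\Pi_w^+\tilde\psi\|_{H^1(-\infty,4wv_0)}^2.
\]
The last two terms are $O(\mathcal X)$. On $s\leq64wv_0$ they are controlled by the local norm in $\mathcal X$. On $s\geq64wv_0$ we use \eqref{slow} with $16w$, after decreasing $w_0$. By \eqref{outer.mass} and \eqref{mass.norm}, it follows that $\QQ_+(v_0)\geq2(M_0-\MA(v_0))-C\mathcal X$. Combining the three inequalities for $\QQ_+$ proves \eqref{fast}, since $\varpi$ increases with $s$.
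\end{proof}

\begin{cor}\label{drift}
For $v\leq T$ we have $0\leq\MA(T)-\MA(v)\la\ep_1^2v^{-2/3}$.
\end{cor}
\begin{proof}
For large $v$, apply \eqref{fast} between the times $v$ and $T$ with $w=v^{-1/3}$, and use \eqref{B2}. For bounded $v$, use $|\varpi-M_0|\ls\ep_1^2$.
\end{proof}

\subsection{Decomposition of the nonlinearity}
We now take $M=\MA(T)$. By Corollary~\ref{drift}, Lemma~\ref{metric} holds with this $M$ for all $v\leq T$. Equation \eqref{KG} gives
\begin{equation}\label{duhamel}
\psi(v)=U(v-1)\psi(1)+\int_1^vU(v-v')f(v')\,dv',\qquad f=-\tfrac12h\psi_s-\tfrac12\int_s^\infty(W-W_M)\psi.
\end{equation}
Define
\begin{equation}\label{sigma}
\sigma(v,R)=\min\big(v^{-4/3}R^{-1/4},\ v^{-1}R^{-1}\big)\leq v^{-10/9}R^{-3/4}.
\end{equation}

\begin{lemma}\label{source}
We have $f(v)=\sum_R(f_R+f_R^{out})$, the sum being over $R=2^jR_0\leq2R_0v$, $j\geq0$. The function $f_R$ is supported in $s\leq2R$, and
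\[
\|f_R\|_{H^3}\ls\ep_1^2v^{7\eta}\sigma(v,R).
\]
The function $f_R^{out}$ vanishes unless $R\geq v^{2/3+2\eta}$. It is $O(\ep_1^2)$ times a function satisfying the hypotheses of Proposition~\ref{outgoing}, with $R'=R$ and $w'\sim R/v$.
\end{lemma}
\begin{proof}
Let $\chi_R=\chi_1(s/R)$ for $R>R_0$, and let $\chi_{R_0}$ complete the partition of unity. Each term that we put into $f_R$ is $O(\ep_1)$ in $H^{N-1}$. Since $\sigma\gtrsim v^{-2}$, by interpolation it suffices to bound its $L^2$ norm by $\la\ep_1^3v^{6\eta}\sigma$. Below, $\mu$ and $b$ are evaluated at $(v,R)$.

The term $\int_s^\infty\chi_R(W-W_M)\psi$ has norm $\la\ep_1\mu b/R^2\ls\ep_1^3\sigma$. If $R<v^{2/3+2\eta}$, or if $v$ is bounded, then $\|\chi_Rh\psi_s\|\la\ep_1\mu b/R\ls\ep_1^3v^{6\eta}\sigma$, and we set $f_R^{out}=0$.

Now let $R\geq v^{2/3+2\eta}$ with $v$ large. Then $b\sim R/v$ and $\sigma=(vR)^{-1}\gtrsim v^{-2}$. First, $\|\chi_Rh_2\psi_s\|\la\ep_1^3v^{-2}$. Next let $w=cR/v$, with $c$ so small that $w\leq w_0$ and $4wv\leq R/2$. Then $v\geq w^{-3}$. Cut off $h_1$ to $[R/4,4R]$, leaving it unchanged on the support of $\chi_R$. Split the result smoothly as $h^{lo}+h^{hi}$, where $h^{lo}$ has frequencies $|\xi|\leq w/8$. By \eqref{h.est},
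\[
|h^{lo}|\la\ep_1^2R/v^2,\qquad|h^{hi}|\la\ep_1^2/(wv^2).
\]
We write
\[
\chi_Rh_1\psi_s=\chi_Rh^{hi}\psi_s+\chi_Rh^{lo}\Pi_w^-\tilde\psi_s+\chi_Rh^{lo}(1-\Pi_w^-)\tilde\psi_s.
\]
The first term has norm $\la\ep_1^3v^{-2}$. By \eqref{slow}, the second has norm $\la\ep_1^3(R/v^2)(v/R^2)=\ep_1^3\sigma$. The third, multiplied by $-\frac12$, is $f_R^{out}$. Indeed, $h^{lo}(1-\Pi_w^-)\tilde\psi_s$ is $O(\ep_1^2)$ in $H^3$ and has Fourier support in $|\xi|\geq1+w/8$. Moreover $wR^{1/2}\gtrsim v^{3\eta}\gg R^\nu$.
\end{proof}

\subsection{Closing the bootstrap}
\begin{prop}\label{inner}
For $v\leq T$ and $R\leq128v^{2/3+\eta}$, we have $\|\psi(v)\|_{L^2(s\leq R)}\ls\ep v^{4\nu}b(v,R)$.
\end{prop}
\begin{proof}
We insert Lemma~\ref{source} into \eqref{duhamel}, and denote the time and radius of a source by $v'$ and $R'$. Let $t=v-v'$, let $w$ be as in Proposition~\ref{decay}, and recall that $\ep_1^2\leq\ep$. By \eqref{U.bounded}, we may take $v$ large. If $t\sim v$ and $R'\ls v^{2/3}$, the factor in \eqref{decay1} is
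\begin{equation}\label{early}
\ls v^{2\nu}b(v,R)R'^{3/4}.
\end{equation}
This handles the initial data. The terms $f_{R'}$ fall into three cases.
\begin{enumerate}[1.]
\item Let $v'\leq v/2$ and $R'\leq v^{2/3}$. We use \eqref{early}. By \eqref{sigma}, $\int\sum_{R'}R'^{3/4}v'^{7\eta}\sigma\,dv'\ls1$.

\item Let $R'>v^{2/3}$. We bound the factor in \eqref{decay1} by $v^{2\nu}\min(1,wR^{3/4})$, and use $\sigma\leq(v'R')^{-1}$. Then $\int\sigma\,dv'\ls v^{-2/3}\log v$ and $\int w\sigma\,dv'\ls v^{-1+\eta}\log v$. The contribution is
\[
\ls\ep v^{C\eta}\min(v^{-2/3},v^{-1}R^{3/4})\leq\ep v^{C\eta-1/3}b.
\]

\item Let $v'>v/2$ and $R'\leq v^{2/3}$. If $R\geq v^{4/9}$, we use $\int wR'^{3/4}\sigma\,dv'\ls v^{-4/9+\eta}\log v$. If $R\leq v^{4/9}$, we use
\[
\int w\min(1,wR'^{3/4})\sigma\,dv'\ls\int\Big(\frac{R'^{3/4}}{\jp t^{2/3}}+\frac{R+R'}{\jp t}\Big)\sigma\,dv'\ls v^{-7/9}+(Rv^{-4/3}+v^{-1})\log v.
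\]
In both cases the contribution is $\ls\ep v^{C\eta-1/9}b$.
\end{enumerate}

By \eqref{early}, the terms $f_{R'}^{out}$ with $v'\leq v^\nu$ contribute $\ls\ep v^{4\nu}b$. Those with $v'>v^\nu$ contribute $O(\ep v^{-\infty})$, by Proposition~\ref{outgoing}. Indeed, part (a) applies if $R\leq R'/4$. Otherwise $v'^{2/3+2\eta}\leq R'\ls v^{2/3+\eta}$, which forces $v'\leq v/2$. Then $w\ls v^{-1/3+\eta}$ and $w'\gtrsim v^{-1/3+2\eta}$, so part (b) applies.
\end{proof}

\begin{cor}\label{global}
If $K$ is large, the solution is global, and \eqref{B1}, \eqref{B2} hold for all $v\geq1$.
\end{cor}
\begin{proof}
The assumptions on $r$ are improved by \eqref{r.est}, since $r_s$ is constant in $s$ beyond the support of $\psi$. Proposition~\ref{inner} gives $\|s^{-1}\psi\|^2\ls\ep^2v^{-4/3+8\nu}+v^{-4/3}\|\psi\|^2$. By Lemma~\ref{energy} and Gr\"onwall's lemma,
\begin{equation}\label{B1.improved}
\|\psi\|_{H^N}+\|\zeta\|\ls\ep,
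\end{equation}
which improves \eqref{B1}. Interpolating with Proposition~\ref{inner} gives $\|\psi\|_{H^1(s\leq R)}\ls\ep v^{5\nu}b$ for $R\leq128v^{2/3+\eta}$. This improves \eqref{B2} in that range.

For larger $R$ put $w=4R/v$, and note that $b(v,R)\gtrsim\min(w,1)$. If $w\geq K^{-1/2}$, then \eqref{B1.improved} gives $\|\psi\|_{H^1}\ls K^{1/2}\ep b$. If $w<K^{-1/2}$, define $v_0$ by $w=v_0^{-1/3+\eta}$. Then $w^{-3}\leq v_0\leq v$ and $wv_0=v_0^{2/3+\eta}$. We combine \eqref{mass.norm}, the monotonicity of $\MA$, \eqref{fast}, and the bound just proved, to get
\[
\|\psi(v)\|_{H^1(s\leq R)}^2\ls w^2\big(\ep^2v^{10\nu}+\ep_1^2v_0^{C\delta-3\eta}\big)\ls K^{2-\eta}\ep^2v^{2\delta}b^2.
\]
So \eqref{B2} is improved for $K$ large. Continuity and the local theory conclude the proof.
\end{proof}

\section{Point-wise asymptotics}
From now on $K$ is fixed, and $M=M_\infty:=\lim_{v\to\infty}\MA(v)=M_0+O(\ep^2)$. By Corollary~\ref{drift}, Lemma~\ref{metric} holds with this $M$ for all $v$. Hence so do \eqref{duhamel} and Lemma~\ref{source}.

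\subsection{The nonlinear tail}
By Lemma~\ref{source}, \eqref{sigma} and Proposition~\ref{outgoing},
\begin{equation}\label{L.source}
|\LL_M(f(v))|+\sum_RR^{3/4}\|f_R(v)\|_{H^3}\ls\ep^2v^{-11/10}.
\end{equation}
We may therefore define
\begin{equation}\label{A.def}
A_*=e^i\LL_M(\psi(1))+\int_1^\infty e^{iv}\LL_M(f(v))\,dv,\qquad\Delta=\psi-\Re\big(A_*u_M(s)\TT_M(v)\big).
\end{equation}

\begin{prop}\label{nonlinear.tail}
For $s_0\leq s\leq R$, we have $|\Delta|+|\Delta_s|+|\Delta_v|\ls_R\ep v^{-5/6-\nu/20}$.
\end{prop}
\begin{proof}
Let $v$ be large. We first bound $[\Delta]_R$ using \eqref{duhamel}. Differentiating \eqref{duhamel} in $v$ produces the extra term $f(v)$. This is harmless, because Lemma~\ref{source} gives
\begin{equation}\label{f.local}
\|f(v)\|_{H^3(s\leq R)}\ls\ep^2v^{-6/5}.
\end{equation}

To the initial data, and to all sources with $v'\leq v^\nu$, we apply Proposition~\ref{tail}. By \eqref{T.der}, $\TT_M(v-v')=e^{iv'}\TT_M(v)+O(v'v^{-3/2})$. These terms thus give $\Re(A_*u_M\TT_M)$, with two errors. The first is $O(\ep v^{-5/6-1/40+C\nu})$. The second comes from the part $v'>v^\nu$ of \eqref{A.def}, and is $O(\ep^2v^{-5/6-\nu/10})$ by \eqref{L.source}.

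Now let $v'>v^\nu$ and $t=v-v'$. The outgoing terms contribute $O(\ep^2v^{-\infty})$, by Proposition~\ref{outgoing}(a). By Proposition~\ref{tail} and \eqref{L.source}, the terms $f_{R'}$ with $2R'\leq t^{8/15}$ contribute
\[
\ls\ep^2\int_{v^\nu}^v\jp t^{-5/6}v'^{-11/10}dv'\ls\ep^2v^{-5/6-\nu/10}.
\]
For the remaining terms, $w/R'\ls\jp t^{-13/15}$. By \eqref{decay2} and $\sigma\leq(v'R')^{-1}$, they contribute
\[
\ls\ep^2v^{C\eta}\int_1^v\jp t^{-13/15}\frac{dv'}{v'}\ls\ep^2v^{-13/15+C\eta}.
\]
Since $\frac{13}{15}>\frac56$, we have proved that $[\Delta]_R\ls\ep v^{-5/6-\nu/10}$.

Next, $P\Delta=2f_s-2\Re\big(A_*u_M'(\TT_M'+i\TT_M)\big)=O(\ep v^{-6/5})$ for $s\leq R$, by \eqref{f.local} and \eqref{T.der}. Lemma~\ref{redshift} therefore extends the bound on $\Delta$ to $s\geq s_0$. Interpolation with \eqref{B1.improved} bounds $\Delta_s$. Finally, we bound $\Delta_v$ by integrating $\rd_s(2\Delta_v+D\Delta_s)=W_M\Delta+P\Delta$ from $s_1$.
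\end{proof}

\subsection{Finishing the proof of Theorem~\ref{main}}\label{finish}
We return to the coordinates $(v,r)$. By \eqref{r.est}, the region $\{s\geq s_0\}$ contains $\{r\geq r_1\}$. Estimate \eqref{main.energy} is the bound $|\varpi-M|\la\mu$ from the proof of Lemma~\ref{metric}; for $s\geq R_0v$ it is trivial. For bounded $r$, \eqref{r.est} and \eqref{h.est} give $|r-s|+|r_s-1|+|\rd_v|_rs|\la\ep^2v^{-2/3}$. So Proposition~\ref{nonlinear.tail} also holds with $r$ in place of $s$.

\emph{The event horizon.} Outgoing null curves solve $dr/dv=\frac12e^\beta\DD$. For bounded $r$ we have $\DD=D_M(r)+O(\ep^2v^{-1/2})$, and for large $r$ we have $e^\beta\DD\gtrsim1$. Suppose a curve satisfies $|r-r_+(M)|>C\ep^2v^{-1/2}$ at some time. Then it either escapes to $r=\infty$ or leaves through $r=r_1$, according to the sign of $r-r_+(M)$. Both behaviors occur and both are open conditions, so some curve $r_\HH(v)$ has neither. It is unique, because $\rd_r(e^\beta\DD)=e^\beta(\Xi-r\phi^2)\geq c$ near $r_+$. This curve is the event horizon, and $|r_\HH-r_+(M)|+|\DD|\ls\ep^2v^{-1/2}$ along it.

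\emph{The normalization of $v$.} We sum the oscillation of $\beta$ over dyadic shells, as in the proof of \eqref{r.est}. For bounded $r$ this gives
\[
|\beta|\la\ep^2\sum_{R\ls\ell}\frac{b(v,R)^2}R\ls\ep^2v^{-10/9}.
\]
The advanced time of Theorem~\ref{main} is therefore
\[
\tilde v=1+\int_1^ve^\beta|_\HH\,dv'=v+v_\infty+O(\ep^2v^{-1/10}),\qquad v_\infty=O(\ep^2).
\]
By \eqref{T.der}, $\TT_M(v)=e^{iv_\infty}\TT_M(\tilde v)+O(v^{-5/6-1/10})$, and likewise for the derivative. This proves \eqref{main.tail}, with $A=e^{iv_\infty}A_*$ and $c_0=\nu/20$. We now write $v$ for $\tilde v$.

\emph{The mass.} Along $\HH$, \eqref{system} and \eqref{main.tail} give
\[
\frac{d\varpi}{dv}=\tfrac12Y\varpi=r^2\Big(\frac{d\phi}{dv}\Big)^2+O(\ep^2v^{-2})=\big(\Im(A\TT_M)\big)^2+O(\ep^2v^{-5/3-c_0}).
\]
We expand the square using \eqref{T.def} and integrate over $[v,\infty)$. The non-oscillating part of the integrand is $\frac12|A|^2v^{-5/3}\sum n^{2/3}|\gamma_M|^{2n-2}$. Every other term has a phase whose derivative is $\gtrsim v^{-2/3}$, up to a polynomial factor in the indices. By van der Corput's lemma and the exponential decay of the coefficients, these terms contribute $O(\ep^2v^{-1})$ in total. This proves \eqref{main.mass}. When $A\neq0$, it also gives the lower bound $\int_v^\infty(d\phi/dv)^2\gtrsim v^{-2/3}$ used in Corollary~\ref{interior}.

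\emph{The amplitude.} By \eqref{L.source} and \eqref{A.def}, $A=e^i\LL_{M_\infty}(\psi(1))+O(\ep^2)$. On the initial cone $s-r=O(\ep^2)$ in $C^1$, so $\psi(1)$ differs from $r\phi_0$ by $O(\ep^3)$ in $H^1$. The kernel in \eqref{L.def} is bounded on $s\leq R_0$, and it converges almost everywhere as $M\to M_0$. Hence it converges in $L^2$. Since $M_\infty=M_0+O(\ep^2)$, \eqref{main.A} follows. \qed

\begin{thebibliography}{FKSY02}
\small
\bibitem[BK04]{BK04} L.~M. Burko and G. Khanna. Universality of massive scalar field late-time tails in black-hole spacetimes. \emph{Phys. Rev. D} 70 (2004), 044018.
\bibitem[COW19]{COW19} J.~A. Crespo, H.~P. de Oliveira and J. Winicour. The affine-null formulation of the gravitational equations: spherical case. arXiv:1910.03439.
\bibitem[DR05]{DR05} M. Dafermos and I. Rodnianski. A proof of Price's law for the collapse of a self-gravitating scalar field. \emph{Invent. Math.} 162 (2005), 381--457.
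\bibitem[DR09]{DR09} M. Dafermos and I. Rodnianski. The red-shift effect and radiation decay on black hole spacetimes. \emph{Comm. Pure Appl. Math.} 62 (2009), 859--919.
\bibitem[DR10]{DR10} M. Dafermos and I. Rodnianski. A new physical-space approach to decay for the wave equation with applications to black hole spacetimes. \emph{XVIth International Congress on Mathematical Physics} (2010), 421--432.
\bibitem[FKSY02]{FKSY02} F. Finster, N. Kamran, J. Smoller and S.-T. Yau. Decay rates and probability estimates for massive Dirac particles in the Kerr--Newman black hole geometry. \emph{Comm. Math. Phys.} 230 (2002), 201--244.
\bibitem[Gaj26]{Gaj26} D. Gajic. Charged scalar fields on Reissner--Nordstr\"om spacetimes I, II. arXiv:2603.28874, arXiv:2603.28861.
\bibitem[Gra90]{Gra90} G.~M. Graf. Asymptotic completeness for $N$-body short-range quantum systems: a new proof. \emph{Comm. Math. Phys.} 132 (1990), 73--101.
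\bibitem[IP22]{IP22} A.~D. Ionescu and B. Pausader. \emph{The Einstein--Klein--Gordon coupled system: global stability of the Minkowski solution}. Princeton University Press, 2022.
\bibitem[Kat66]{Kat66} T. Kato. Wave operators and similarity for some non-selfadjoint operators. \emph{Math. Ann.} 162 (1966), 258--279.
\bibitem[Kom13]{Kom13} J. Kommemi. The global structure of spherically symmetric charged scalar field spacetimes. \emph{Comm. Math. Phys.} 323 (2013), 35--106.
\bibitem[KT01]{KT01} H. Koyama and A. Tomimatsu. Asymptotic tails of massive scalar fields in a Schwarzschild background. \emph{Phys. Rev. D} 64 (2001), 044014.
\bibitem[LM16]{LM16} P.~G. LeFloch and Y. Ma. The global nonlinear stability of Minkowski space for self-gravitating massive fields. \emph{Comm. Math. Phys.} 346 (2016), 603--665.
\bibitem[LO19]{LO19} J. Luk and S.-J. Oh. Strong cosmic censorship in spherical symmetry for two-ended asymptotically flat initial data II: the exterior of the black hole region. \emph{Ann. PDE} 5 (2019), 6.
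\bibitem[Olv74]{Olv74} F.~W.~J. Olver. \emph{Asymptotics and special functions}. Academic Press, 1974.
\bibitem[PSV23]{PSV23} F. Pasqualotto, Y. Shlapentokh-Rothman and M. Van de Moortel. The asymptotics of massive fields on stationary spherically symmetric black holes for all angular momenta. arXiv:2303.17767.
\bibitem[Ree88]{Ree88} M.~J. Rees. Tidal disruption of stars by black holes of $10^6$--$10^8$ solar masses in nearby galaxies. \emph{Nature} 333 (1988), 523--528.
\bibitem[Sha26]{Sha26} C. Shao et al. Nonlinear tails of massive scalar fields around a black hole. arXiv:2601.16016.
\bibitem[SS87]{SS87} I.~M. Sigal and A. Soffer. The $N$-particle scattering problem: asymptotic completeness for short-range systems. \emph{Ann. of Math.} 126 (1987), 35--108.
\bibitem[SV24]{SV24} Y. Shlapentokh-Rothman and M. Van de Moortel. Polynomial time decay for solutions of the Klein--Gordon equation on a subextremal Reissner--Nordstr\"om black hole. arXiv:2401.00048.
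\bibitem[VdM18]{VdM18} M. Van de Moortel. Stability and instability of the sub-extremal Reissner--Nordstr\"om black hole interior for the Einstein--Maxwell--Klein--Gordon equations in spherical symmetry. \emph{Comm. Math. Phys.} 360 (2018), 103--168.
\bibitem[VdM22]{VdM22} M. Van de Moortel. Decay of weakly charged solutions for the spherically symmetric Maxwell-charged-scalar-field equations on a Reissner--Nordstr\"om exterior space-time. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022), 283--404.
\bibitem[VdM25]{VdM25} M. Van de Moortel. An extension of the $r^p$ method for wave equations with scale-critical potentials and first-order terms. arXiv:2505.13711.
\end{thebibliography}
\end{document}
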